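# Metaplectic orbital integrals, the fundamental lemma, and Shimura lifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $n$-fold metaplectic cover of a split simply connected group $G$ shares its Iwahori–Hecke algebra with a linear group $H$, whose root system is a rescaling of that of $G$. This is expected to reflect a correspondence of automorphic forms that generalizes Shimura's.

In the first part of the paper we construct a canonical lift of the norm map from $H$ to the cover. It exists for every $G$, every cover and every base field of characteristic zero, and it satisfies a product formula. We prove the resulting fundamental lemma for the unit of the Hecke algebra.

In the second part we construct global Shimura lifts, in all Cartan types, for covers whose degree is odd and very good for $G$. The cusp forms are subject to a supercuspidality condition at two places.

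## 1. Introduction

A metaplectic cover $\widetilde G$ of a split simply connected group $G$ is specified by its degree $n$ and a quadratic form $\mathbf Q$. These data determine a rescaled root system $\Phi^m$ and an affine Hecke algebra $\widetilde H^m$. Sahi, Stokman and Venkateswaran [SSV] used this algebra to explain the Chinta–Gunnells action, which governs Whittaker functions on $\widetilde G$.

For the appropriate lattice and parameter, $\widetilde H^m$ is the Iwahori–Hecke algebra both of $\widetilde G$ and of a linear group $H$ [Sa, GG]. Hence an unramified genuine representation of $\widetilde G$ determines an unramified representation of $H$, called its *Shimura lift*. A basic question, going back to Kazhdan and Patterson [KP], is whether this lift takes automorphic forms to automorphic forms. We prove two theorems about this question.

### 1.1. The Shimura correspondence

To compare the trace formulas of $\widetilde G$ and $H$ one must solve two problems.

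The first is to transfer conjugacy classes. A norm map sends stable classes of $H$ to stable classes of $G$. However, the fibres of $\widetilde G\to G$ over two stably conjugate elements have no evident identification. One has to select an element in each fibre, coherently over all completions of a number field.

The second is the fundamental lemma, which says that the units of the two spherical Hecke algebras have matching orbital integrals.

Covers of $GL_2$ were treated by Flicker [Fl], and covers of $GL_r$ by Kazhdan–Patterson [KP] and Flicker–Kazhdan [FK]. There Kazhdan reduced the fundamental lemma to an identity on linear groups, which was proved by Waldspurger [Wa91]. W.-W. Li [Li11] solved both problems for the double cover of $Sp_{2r}$, using the character of the Weil representation. He later defined stable conjugacy for the higher covers of $Sp_{2r}$ [Li20]. These constructions use features of the particular groups. We know of no earlier solution of either problem for general $G$.

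### 1.2. Our results

**Theorem A.** *Let $G$ be split, simply connected and almost simple, and let $\mathbf Q$ and $n$ be arbitrary.*

**(i)** *Over any field of characteristic zero containing $\mu_n$, there is a canonical lift $\widetilde N(\delta,\gamma)\in\widetilde G$ of each norm $\gamma$ of a $G$-regular element $\delta$ of $H$. It commutes with conjugation and with field extension. Over a number field the local lifts satisfy a product formula.*

**(ii)** *Over a $p$-adic field with $p$ large, the stable orbital integrals defined by this lift satisfy*
$$\mathrm{SO}(\delta,\mathbf 1_{\widetilde K})=\mathrm{SO}(\delta,\mathbf 1_{K_H})\qquad\text{for all $G$-regular }\delta .$$

See Proposition 3.6 and Theorem 4.1. The lift is constructed from Galois descent for $K_2$ and normalized on Steinberg's cross-section.

To prove (ii), we show that near a semisimple element the cover contributes exactly an endoscopic character of the centralizer. The corresponding endoscopic group has the root system of a centralizer in $H$, up to rescaling. We then apply Ngô's standard and nonstandard fundamental lemmas [Ng]. Converting the cover into such a character is Kazhdan's idea for $GL_r$, and the descent follows the pattern of [Li11].

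Call $n$ *very good* for $G$ if it is odd and in addition:

- prime to $r$, when $G=SL_r$;
- prime to $3$, when $G$ is exceptional;
- prime to $5$, when $G=E_8$.

Thus every odd $n$ is very good for $Sp_{2r}$ $(r\ge2)$ and $\mathrm{Spin}_k$ $(k\ge7)$. If $n$ is very good and prime to the value of $\mathbf Q$ on short coroots, then $H=G$.

**Theorem B.** *Assume that $n>1$ is very good and prime to the value of $\mathbf Q$ on short coroots. Let $F$ be a number field containing $\mu_n$, and let $\tilde\pi$ be a genuine cuspidal automorphic representation of $\widetilde G(\mathbb A)$. Suppose that $\tilde\pi$ is toral supercuspidal at two places of large residue characteristic. Then there is a cuspidal automorphic representation $\pi$ of $G(\mathbb A)$ such that $\pi_v$ is the Shimura lift of $\tilde\pi_v$ for almost all $v$.*

Toral supercuspidals are those of Adler [Ad], and they are recalled in Subsection 5.2. The proof separates Satake parameters with the commuting Bernstein–Zelevinsky generators of $\widetilde H^m$. This adapts Labesse's elementary functions [La].

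The results have the following limits. Theorem A(ii) concerns the unit element and the group $H$, and not the other endoscopic groups of $\widetilde G$. For even $n$ we expect other Hecke operators to require an additional Weil index. We have not compared our normalization with that of [Li11]. Theorem B is not proved for other $n$, or without its local hypothesis.

### 1.3. The structure of the paper

Section 2 introduces the cover and the norm map. Section 3 constructs the canonical lift. Section 4 proves the fundamental lemma, and Section 5 proves Theorem B.

## 2. The metaplectic cover

All fields have characteristic zero and contain $\mu_n$. We fix an embedding $\mu_n\subset\mathbb C^\times$. We write $\Gamma$ for the absolute Galois group of the field under discussion.

### 2.1. The metaplectic structure

Fix a pinning of $G$ over $\mathbb Z$, with torus $A$, Weyl group $W$ and cocharacter lattice $Y$. Let $\mathbf Q:Y\to\mathbb Z$ be a $W$-invariant quadratic form, with bilinear form $\mathbf B$. For a root $\alpha$ put
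$$m(\alpha)=\frac{n}{\gcd(n,\mathbf Q(\alpha^\vee))},\qquad e(\alpha)=\frac{\mathbf Q(\alpha^\vee)}{\gcd(n,\mathbf Q(\alpha^\vee))}.$$
These two integers are coprime.

Let $Y_n=\{y\in Y\mid \mathbf B(y,Y)\subseteq n\mathbb Z\}$. Let $H$ be the split group with cocharacter lattice $Y_n$, coroots $m(\alpha)\alpha^\vee$ and roots $\alpha_H=\alpha/m(\alpha)$. In the notation of [SSV], the coroots of $G$ and $H$ form $\Phi$ and $\Phi^m$. Since $\mathbf B(\alpha^\vee,y)=\mathbf Q(\alpha^\vee)\alpha(y)$, we have
$$\tfrac1n\mathbf B(\alpha^\vee,y)=e(\alpha)\,\alpha_H(y),\qquad y\in Y_n. \tag{2.1}$$

Let $T$ be a maximal torus of $G$ over a field $E$. Then $\Gamma$ acts on $X_*(T)\simeq Y$ through $W$, so the sublattice $Y_n$ defines an $E$-torus $T_H$. The inclusion $Y_n\subseteq Y$ and the map $y\mapsto ny$ give isogenies
$$N:T_H\to T,\qquad P:T\to T_H,\qquad N(P(t))=t^n.$$

### 2.2. The central extension

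The form $\mathbf Q$ determines central extensions
$$1\to K_2(E)\to\widehat G(E)\to G(E)\to1,$$
functorial in $E$ [BD]. Root subgroups lift canonically. On a split maximal torus the commutator is $[y(a),y'(b)]=\{a,b\}^{\mathbf B(y,y')}$.

If $T$ splits over $E$, define a pairing $T(E)\times T_H(E)\to K_2(E)$ by
$$\langle y(a),y'(b)\rangle=\{a,b\}^{\mathbf B(y,y')/n}.$$
It satisfies
$$\langle t,\delta\rangle^n=[t,N\delta],\qquad \langle t,Pt'\rangle=[t,t']. \tag{2.2}$$

Put $\widetilde G(E)=\widehat G(E)/K_2(E)^n$. For a $p$-adic field $F$ with ring of integers $O$, the Hilbert symbol identifies $K_2(F)/n$ with $\mu_n$, and $\widetilde G(F)$ is the metaplectic cover. If $p\nmid n$, there is a canonical splitting $\mathbf k$ over $K=G(O)$, which agrees with the lifts of the root subgroups. For any $g\in G(E)$, the $n$-th power $\tilde g^n$ of a lift does not depend on the lift.

### 2.3. The norm map

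Call $\delta\in H(E)$ *$G$-regular* if it is conjugate over $\bar E$ to an element $a\in A_H$ with $N(a)$ regular. A *norm* of $\delta$ is an element $\gamma\in G(E)$ conjugate to $N(a)$ over $\bar E$.

Since $G$ is simply connected, $N(a)$ has trivial stabilizer in $W$. So if $T$ is the centralizer of $\gamma$, the centralizer of $\delta$ is canonically $T_H$, and $N\delta=\gamma$.

Steinberg's cross-section [St] is
$$\Sigma(c)=\prod_i x_{\alpha_i}(c_i)\,w_{\alpha_i},\qquad w_\alpha=x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1),$$
where the product is over the simple roots in a fixed order. It consists of regular elements in every characteristic, and it maps isomorphically onto $A/W$ over $\mathbb Z$. Hence every $G$-regular $\delta$ has exactly one norm of the form $\Sigma(c)$. The same product of lifted root elements defines a lift $\widetilde\Sigma(c)\in\widetilde G(E)$.

## 3. The canonical lift

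### 3.1. Transport along stable conjugacy

We use the following descent theorem of Suslin [Su]; see also [Ka, §3].

**Theorem 3.1.** *Let $X$ be a geometrically integral $E$-variety. Then $K_2(E)\to K_2(E(X))$ is injective, and*
$$K_2(E(X))/K_2(E)\ \xrightarrow{\ \sim\ }\ \big(K_2(\bar E(X))/K_2(\bar E)\big)^\Gamma .$$

In particular, an element of $K_2(E(X))$ that becomes constant over $\bar E$ lies in $K_2(E)$.

View a point $X\in(G/T)(E)$ as a $T$-torsor inside $G$. Conjugation by any of its geometric points gives the same $E$-embedding $\iota_X:T\to G$. Let $x$ be the generic point of $X$.

Let $\delta\in T_H(E)$ be any element, and put $\gamma=N\delta$. For $x_0\in X(\bar E)$, the class of $\langle x_0^{-1}x,\delta\rangle$ modulo $K_2(\bar E)$ does not depend on $x_0$. It is therefore $\Gamma$-invariant. By Theorem 3.1 it is represented by an element $b\in K_2(E(X))$, unique up to $K_2(E)$.

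**Definition 3.2.** For a lift $\hat\gamma\in\widehat G(E)$ of $\gamma$, put
$$\tau_{X,\delta}(\hat\gamma)=b^{-n}\,x\hat\gamma x^{-1}.$$

Over $\bar E$, formula (2.2) shows that this is a constant multiple of $x_0\hat\gamma x_0^{-1}$. By Theorem 3.1 it lies in $\widehat G(E)$. Changing $b$ multiplies it by an element of $K_2(E)^n$.

Thus $\tau_{X,\delta}$ is a well-defined bijection between the fibres of $\widetilde G(E)$ over $\gamma$ and over $\iota_X(\gamma)$. It is compatible with extension of $E$.

**Lemma 3.3.**

**a.** *Let $T_1\to T$ be a homomorphism of $E$-tori, and let $X_1\to X$ be an equivariant map from a $T_1$-torsor. Applying Definition 3.2 to the generic point of $X_1$ gives the same map $\tau_{X,\delta}$.*

**b.** *For $g\in G(E)$ we have $\tau_{gX,\delta}=g\,\tau_{X,\delta}\,g^{-1}$, and $\tau_{T,\delta}$ is the identity.*

**c.** *We have $\tau_{X,\delta\delta'}(\tilde\gamma\tilde\gamma')=\tau_{X,\delta}(\tilde\gamma)\,\tau_{X,\delta'}(\tilde\gamma')$.*

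**d.** *For $t\in T(E)$ and $t'=\iota_X(t)$ we have $\tau_{X,Pt}(\tilde t^{\,n})=\tilde t'^{\,n}$.*

*Proof.* **b.** The first formula is clear. For $X=T$, the map is multiplication by the constant $a=b(t)^{-n}[t,\gamma]$, with $t$ generic.

Take independent generic points $t,t'$. Then $b(tt')b(t)^{-1}b(t')^{-1}$ lies in $K_2(E)$ by Theorem 3.1. The commutator is multiplicative, so $a\equiv a^2$ modulo $n$-th powers. Hence $a$ is an $n$-th power.

**a.** Consider the $(T_1\times T)$-torsor $X_1\times T$. It maps dominantly to $X$, so it gives the same map as $X$. By part b it also gives the same map as $X_1$.

**c.** The element $b$ attached to $\delta\delta'$ can be taken to be the product of those attached to $\delta$ and $\delta'$.

**d.** By (2.2) we may define $b$ by $x\hat tx^{-1}=b\,\hat t'$. Now take $n$-th powers. ∎

### 3.2. Descent to a centralizer

Let $F$ be $p$-adic and let $\delta\in T_H(F)$. Let $M$ be the centralizer of $\gamma=N\delta$, which is connected. Let $M_{sc}$ be the simply connected cover of its derived group, with maximal torus $T_{sc}$ lying over $T$.

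For $y\in X_*(T_{sc})$, let $\kappa_\delta(y)$ be the value at $\delta$ of the character $\frac1n\mathbf B(y,\cdot)$ of $T_H$. A root $\alpha$ of $M$ satisfies $\alpha_H(\delta)^{m(\alpha)}=\alpha(\gamma)=1$. By (2.1),
$$\kappa_\delta(\alpha^\vee)=\alpha_H(\delta)^{e(\alpha)}\in\mu_n,\qquad\text{and}\qquad \kappa_\delta(\alpha^\vee)=1\iff\alpha_H(\delta)=1. \tag{3.1}$$
Since $\mu_n\subset F$, the character $\kappa_\delta$ is $\Gamma$-invariant.

By Tate–Nakayama duality, any $\Gamma$-invariant character $\kappa$ of $X_*(T_{sc})$ is a character of $H^1(F,T_{sc})$. For $X\in(M/T)(F)$, the preimage $X_1$ of $X$ in $M_{sc}$ is a $T_{sc}$-torsor. We write $\kappa(X)$ for the value of $\kappa$ on its class.

**Proposition 3.4.** *For $X\in(M/T)(F)$ we have*
$$\tau_{X,\delta}(\tilde\gamma)=\kappa_\delta(X)^{\pm1}\,\tilde\gamma,$$
*where the sign depends only on conventions.*

*Proof.* We first show that $M_{sc}(E)$ commutes with $\hat\gamma$ for every field $E\supseteq F$. The map $g\mapsto[g,\gamma]$ is a homomorphism. It is trivial over $\bar E(M_{sc})$, because the points of a split simply connected group over an infinite field form a perfect group. So its value at the generic point is a constant $a\in K_2(E)$, and $a=a^2$. Every $E$-point is a quotient of two generic points, and the claim follows from Theorem 3.1.

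Now apply Lemma 3.3a to $X_1$. It gives $\tau_{X,\delta}(\hat\gamma)=b^{-n}\hat\gamma$, with $b\in K_2(F(X_1))$ and $b^n\in K_2(F)$.

Write $\kappa_\delta(y)=\zeta^{\lambda(y)}$, where $\zeta$ is a primitive $n$-th root of unity and $\lambda\in X^*(T_{sc})$. The class of $\lambda$ modulo $n$ is $\Gamma$-invariant. Over $\bar F$, the element $b$ equals $\{f,\zeta\}$ modulo constants, where $f=\lambda(x_0^{-1}x)$.

To compute $b^n$ we use the complex $\mathbb Z(2)$ of [Lc]. For any field $E$ it satisfies $H^2(E,\mathbb Z(2))=K_2(E)$ and $H^3(E,\mathbb Z(2))=0$, and its reduction modulo $n$ is $\mu_n^{\otimes2}$. Let $C$ be the cone of $R\Gamma(F,-)\to R\Gamma(F(X_1),-)$. Then
$$H^1(C,\mu_n)=(\bar F(X_1)^\times/n)^\Gamma,\qquad H^2(C,\mathbb Z(2))=K_2(F(X_1))/K_2(F).$$

The Bockstein of $f\otimes\zeta\in H^1(C,\mu_n^{\otimes2})$ is the class of $b^{\pm1}$, since by Theorem 3.1 this can be checked over $\bar F$. Hence, in additive notation, $f\otimes\zeta$ is represented by an integral cochain whose differential is $\pm nb+a$, with $a$ a cocycle over $F$. The class of $a$ modulo $n$ is the boundary of $f\otimes\zeta$ in $H^2(F,\mu_n^{\otimes2})$. This boundary is therefore the Galois symbol of $b^{\mp n}$.

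Finally, $f$ is a unit on $X_{1,\bar F}$, and the extension
$$1\to\bar F^\times\to\bar F[X_1]^\times\to X^*(T_{sc})\to0$$
has class $\pm[X_1]$. So the boundary of $f$ in the Brauer group is $\pm[X_1]\cup\partial\lambda$, where $\partial\lambda\in H^1(F,X^*(T_{sc}))$ is the Bockstein of $\lambda$ modulo $n$. This cup product is the Tate–Nakayama pairing. The Hilbert symbol of $b^n$ is thus $\kappa_\delta(X)^{\pm1}$. ∎

### 3.3. The lift

**Definition 3.5.** Let $\delta\in H(E)$ be $G$-regular. Let $\Sigma(c)$ be its norm on the cross-section, with centralizer $T$. Every norm of $\delta$ has the form $\gamma=\iota_X(\Sigma(c))$ for a unique $X\in(G/T)(E)$. Put
$$\widetilde N(\delta,\gamma)=\tau_{X,\delta}\big(\widetilde\Sigma(c)\big).$$

**Proposition 3.6.** *The lift $\widetilde N(\delta,\gamma)$ depends on $\delta$ only through its stable class. It is equivariant for conjugation of $\gamma$ by $G(E)$, and compatible with field extension.*

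*If $F$ is a number field, $\delta\in H(F)$ and $\gamma\in G(F)$, then the local lifts together give the image of $\gamma$ under the canonical splitting $G(F)\to\widetilde G(\mathbb A)$.*

*Proof.* The first assertions follow from the construction and Lemma 3.3b. The local lifts are the images of one element of $\widehat G(F)/K_2(F)^n$. The canonical splitting is induced by the map $\widehat G(F)\to\widetilde G(\mathbb A)$, which kills $K_2(F)$ by Hilbert reciprocity. ∎

This proves Theorem A(i).

## 4. The fundamental lemma

### 4.1. Orbital integrals

Let $F$ be $p$-adic. We call $p$ *large* if it exceeds a constant depending only on $G$, $n$ and the ramification index of $F$. The constant is chosen so that:

- $p\nmid n|W|$;
- $\log$ identifies topologically unipotent elements with topologically nilpotent ones, respecting integral points and Moy–Prasad filtrations;
- Theorem 4.2 below holds for all groups that occur.

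Over a number field this excludes finitely many places.

Let $L$ be a reductive $O$-group with maximal $F$-torus $T$. We give $(L/T)(F)$ the measure defined by an invariant top form. We normalize it to be, on $L(F)/T(F)$, the quotient of the Haar measures that give volume one to $L(O)$ and to the parahoric subgroup of $T(F)$.

This measure does not change when $L$ is replaced by $L_{sc}$. Indeed, isogenies of degree prime to $p$ preserve the Lie algebras of the connected integral models and the numbers of points of their special fibres.

Functions on the cover are anti-genuine: $\tilde f(\zeta g)=\zeta^{-1}\tilde f(g)$ for $\zeta\in\mu_n$. For a $G$-regular $\delta$ with norm $\gamma$, define
$$\mathrm{SO}(\delta,\tilde f)=|D_G(\gamma)|^{1/2}\int_{(G/T)(F)}\tilde f\big(\widetilde N(\delta,\iota_X\gamma)\big)\,dX,$$
$$\mathrm{SO}(\delta,f)=|D_H(\delta)|^{1/2}\int_{(H/T_H)(F)}f(\iota_X\delta)\,dX,$$
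where $D$ is the Weyl discriminant.

Let $\mathbf 1_{\widetilde K}$ be supported on $\mu_n\mathbf k(K)$ and equal to $1$ on $\mathbf k(K)$. Let $K_H=H(O)$.

**Theorem 4.1.** *If $p$ is large, then $\mathrm{SO}(\delta,\mathbf 1_{\widetilde K})=\mathrm{SO}(\delta,\mathbf 1_{K_H})$ for all $G$-regular $\delta\in H(F)$.*

The proof occupies the next two subsections.

### 4.2. Integrals on Lie algebras

Let $M$ be a reductive $O$-group. Let $U\in\mathfrak m(F)$ be regular semisimple and topologically nilpotent, with centralizer $T$. For a $\Gamma$-invariant character $\kappa$ of $X_*(T_{sc})$ put
$$I^\kappa(M,U)=|D_M(U)|^{1/2}\int_{(M/T)(F)}\kappa(X)\,\mathbf 1_{\mathfrak m(O)}(\iota_XU)\,dX.$$
This depends only on $M_{sc}$ and on the component of $U$ in its Lie algebra.

Let $R_\kappa$ be the set of roots $\alpha$ of $M$ with $\kappa(\alpha^\vee)=1$, and let $W_\kappa$ be its Weyl group. Call $\kappa$ *unramified* if inertia acts on $X_*(T_{sc})$ through $W_\kappa$. In that case $(T_{sc},R_\kappa)$ defines an unramified endoscopic group $M'$ of $M_{sc}$, and $U$ defines a stable class $U'$ in its Lie algebra.

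**Theorem 4.2** ([Ng, Théorèmes 1.11.1, 1.12.7]; in characteristic zero [Wa06, Wa08, CHL]). *Let $p$ be large.*

**a.** *If $\kappa$ is unramified and $U\in\mathfrak m(O)$ has regular reduction, then $I^\kappa(M,U)=I^1(M',U')$.*

**b.** *Let $M'$ and $M''$ be unramified groups whose root systems differ by a $\Gamma$-equivariant rescaling of the roots by $p$-units. If $U'$ and $U''$ correspond under the resulting identification of Cartan subalgebras of the derived groups, then $I^1(M',U')=I^1(M'',U'')$.*

Part a is stated in [Ng] for $U$ on the Kostant section; compare [Ko99]. Our $U$ is $M_{ad}(O)$-conjugate to such an element by Lang's theorem, because regular nilpotent elements have connected centralizer in the adjoint group.

The next two lemmas are essentially due to Kottwitz [Ko86, §7].

**Lemma 4.3.** *If $\kappa$ is not unramified, then $I^\kappa(M,U)=0$.*

*Proof.* Let $Z$ be the centre of $M_{sc}$. Translating $X$ by $g\in M_{ad}(O)$ multiplies the integrand by $\kappa(\partial g)$, where $\partial g\in H^1(F,Z)$ is the boundary class. By Lang's theorem $\partial g$ runs through all unramified classes. So if the integral is nonzero, $\kappa$ annihilates them.

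Extend $\kappa$ to a character $\kappa'$ of $X_*(T_{ad})$. Under Tate duality, the restriction of $\kappa$ to $H^1(F,Z)$ is the class of the cocycle $\sigma\mapsto\sigma\kappa'/\kappa'$, up to inversion. This class must then be unramified, so inertia fixes $\kappa'$.

Inertia acts through the Weyl group of $M$. Also $\kappa'$ is a point of a maximal torus of a simply connected complex group. By Steinberg's connectedness theorem its stabilizer in the Weyl group is $W_\kappa$. Hence $\kappa$ is unramified. ∎

A compact element has a topological Jordan decomposition $su$, with $s$ of finite order prime to $p$ and $u$ topologically unipotent.

**Lemma 4.4.** *Let $L$ be a reductive $O$-group, and let $\gamma=su\in L(O)$ have centralizer a torus $T$. Let $M$ be the connected centralizer of $s$, a reductive $O$-group. Let $\varphi$ be a left $L(O)$-invariant function on $(L/T)(F)$, supported where $\iota_X\gamma\in L(O)$. Then*
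$$\int_{(L/T)(F)}\varphi=\int_{(M/T)(F)}\varphi,\qquad |D_L(\gamma)|=|D_M(\log u)|.$$

*Proof.* Let $d$ be the order of $s$. In the closed $O$-subscheme $g^d=1$ of $L$, conjugacy classes are open and closed. So the orbit map $L/M\to L$ is finite over $O$.

If $\iota_X\gamma\in L(O)$, then $\iota_Xs\in L(O)$. Hence $X$ lies over $(L/M)(O)$, which equals $L(O)/M(O)$ by Lang's theorem and has volume one. This gives the first formula. For the second, $\alpha(\gamma)-1$ is a unit for every root $\alpha$ outside $M$. ∎

### 4.3. Proof of Theorem 4.1

Both sides vanish unless $\delta$ is compact, so write $\delta=\delta_s\delta_u$. Take the norm $\gamma=\Sigma(c)=su$. The coordinates $c_i$ are integral. Hence $\gamma\in K$, the reduction of $\gamma$ is regular, and $\widetilde\Sigma(c)=\mathbf k(\gamma)$.

Let $M$ be the centralizer of $s=N\delta_s$. Then $U=\log u\in\mathfrak m(O)$ has regular reduction. Put $\kappa=\kappa_{\delta_s}$.

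**Step 1: the metaplectic side.** Let $u_1$ be the topologically unipotent $n$-th root of $u$, so that $\delta_u=Pu_1$ and $\mathbf k(u)=\tilde u_1^n$. Suppose that $X\in(M/T)(F)$ and $\iota_Xu\in K$. Then also $\iota_Xu_1\in K$. Lemma 3.3c,d and Proposition 3.4 give
$$\widetilde N(\delta,\iota_X\gamma)=\tau_{X,\delta_s}(\mathbf k(s))\;\tau_{X,Pu_1}(\tilde u_1^n)=\kappa(X)^{\pm1}\,\mathbf k(s)\,\mathbf k(\iota_Xu).$$
By Lemma 4.4,
$$\mathrm{SO}(\delta,\mathbf 1_{\widetilde K})=I^{\kappa^{\mp1}}(M,U). \tag{4.1}$$

By (3.1), the set $R_\kappa=R_{\kappa^{-1}}$ consists of the roots $\alpha$ with $\alpha_H(\delta_s)=1$. After the rescaling $\alpha\mapsto\alpha_H$, it is therefore the root system of the connected centralizer of $\delta_s$ in $H$.

**Step 2: the ramified case.** Suppose that $\kappa$ is not unramified. Then (4.1) vanishes by Lemma 4.3.

If a stable conjugate $\delta'$ of $\delta$ lay in $K_H$, the connected centralizer of $\delta'_s$ would be unramified. Inertia would then act on $X_*(T_H)$ through $W_\kappa$, which it does not. So the linear side vanishes too.

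**Step 3: the unramified case.** Let $w\in W$ give the action of a Frobenius element on $X_*(T_H)$. Choose a maximal $O$-torus $S\subset H$ on which Frobenius acts by $w$. The torsion point $\delta_s$ has order prime to $p$, so it corresponds to a point $s'\in S(O)$. Let $H'$ be its connected centralizer.

The Galois actions on $X_*(S)$ and $X_*(T_H)$ agree modulo $W_\kappa$. So $\log\delta_u$ defines a point of the adjoint quotient of $\mathfrak h'$. The Kostant section lifts it to a topologically nilpotent element $U''\in\mathfrak h'(O)$. The element $s'\exp U''\in K_H$ is stably conjugate to $\delta$, and Lemma 4.4 gives
$$\mathrm{SO}(\delta,\mathbf 1_{K_H})=I^1(H',U'').$$

By Theorem 4.2a, (4.1) equals $I^1(M',U')$, where $M'$ has root system $R_\kappa$. The root systems of $M'$ and $H'$ differ by the factors $m(\alpha)$, which are $p$-units. The differential of $N$ sends $\log\delta_u$ to $U$, so $U'$ and $U''$ correspond. Theorem 4.2b completes the proof. ∎

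### 4.4. Covers of odd degree

Suppose that $n$ is odd and $Y_n=nY$. Then $P$ identifies $H$ with $G$, and $N\delta=\delta^n$. For $\delta\in G(F)$ with $\delta^n$ regular, put
$$J(\delta,\tilde f)=|D(\delta^n)|^{1/2}\sum_{\delta'}O(\tilde\delta'^n,\tilde f).$$
Here $\delta'$ runs over the conjugacy classes in the stable class of $\delta$, and $O$ denotes the orbital integral.

We say that $\tilde f$ and $f$ *match* if $J(\delta,\tilde f)=\mathrm{SO}(\delta,f)$ for all such $\delta$, with the same measures on both sides. This definition makes sense over every local field.

**Corollary 4.5.** *If $p$ is large, then $\mathbf 1_{\widetilde K}$ and $\mathbf 1_K$ match.*

*Proof.* By Lemma 3.3d, $\widetilde N(\delta,\delta'^n)=\epsilon\,\tilde\delta'^n$ with $\epsilon\in\mu_n$ independent of $\delta'$. By Theorem 4.1,
$$J(\delta,\mathbf 1_{\widetilde K})=\epsilon\,\mathrm{SO}(\delta,\mathbf 1_K).$$
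Since $n$ is odd, it suffices to show that the left side is real.

Its complex conjugate is $J(\delta^{-1},\mathbf 1_{\widetilde K})$. The Chevalley involution preserves $\mathbf Q$, so it lifts to an automorphism of $\widetilde G(F)$ that is trivial on $\mu_n$. This automorphism preserves $\mathbf k(K)$, because $K$ is perfect. It carries the stable class of $\delta^{-1}$ to that of $\delta$, which proves the claim. ∎

## 5. Shimura lifts

In this section $n$ and $\mathbf Q$ are as in Theorem B. Then $\mathbf B$ is nondegenerate modulo $n$, so Subsection 4.4 applies. The number field $F$ is totally complex, since it contains $\mu_n$.

### 5.1. Maximal tori

**Lemma 5.1.** *Let $T$ be a maximal torus of $G$ over a field $E$.*

**a.** *The group $T[n](E)$ lies in the maximal split subtorus of $T$.*

**b.** *Suppose that $E=F$. Let $\gamma\in T(F)$ commute with $T(F_v)$ in the cover for almost all $v$. Then $\gamma$ is an $n$-th power in $T(F)$.*

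*Proof.* We first show that for each prime $\ell\mid n$, the $W$-module $Y\otimes\mathbb Z_\ell$ is a direct summand of a permutation module. It suffices to check this on a Sylow $\ell$-subgroup.

In the classical types that subgroup permutes coordinates, and the claim is clear. In the exceptional types it is trivial unless $(G,\ell)$ is $(E_6,5)$, $(E_7,5)$, $(E_7,7)$ or $(E_8,7)$. In these cases it is cyclic of order $\ell$ and lies in the Weyl group of a subsystem $A_\ell$. The root lattice of $A_\ell$ has discriminant $\ell+1$. So over $\mathbb Z_\ell$ it is a summand both of $Y$ and of $\mathbb Z^{\ell+1}$, with trivial action on the complements.

**a.** It follows that $H^1(W',Y\otimes\mathbb Z_\ell)=0$ for every subgroup $W'\subseteq W$. Hence $(Y/n)^\Gamma=Y^\Gamma/n$, which is the assertion.

**b.** For almost all $v$, the torus $T$ is unramified and $\gamma\in T(O_v)$. Let $k$ be the residue field, with $q$ elements, and let $\varpi$ be a uniformizer. For a Frobenius-invariant cocharacter $y$, the tame symbol gives
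$$[y(\varpi),\gamma]=\mathbf B(y,\cdot)(\bar\gamma)^{\pm(q-1)/n}.$$

The dual of $T(k)/n$ is the group of Frobenius invariants in $X^*(T)/n$. By part a and the nondegeneracy of $\mathbf B$, these invariants are exactly the characters $\mathbf B(y,\cdot)$ just used. So $\gamma$ is an $n$-th power in $T(F_v)$ for almost all $v$.

The module $T[n]$ is a summand of a sum of modules $\mathrm{Res}_{E_i/F}\,\mu_d$ with $d\mid n$. By Kummer theory and Chebotarev's theorem, a class in $H^1(F,T[n])$ that is trivial almost everywhere is trivial. ∎

### 5.2. Matching functions

We need four kinds of matching pairs in addition to Corollary 4.5. The first works at every finite place, including those dividing $n$.

**Lemma 5.2.** *Let $v$ be finite, and let $\mathcal K\subset G(F_v)$ be a sufficiently small compact open subgroup, lifted to the cover. Then the idempotent $\tilde f$ of $\mathcal K$ has a matching function.*

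*Proof.* Choose a small invariant open and closed neighbourhood $\mathcal U$ of the nilpotent cone, and take $\mathcal K\subset\exp(n\,\mathcal U)$. The lift of $\exp(nU)$ is the $n$-th power of any lift of $\exp U$.

Suppose that $O(\tilde\delta^n,\tilde f)\ne0$, and let $T$ be the centralizer of $\delta$. Then $\delta=z\exp U$, with $U\in\mathfrak t\cap\mathcal U$ and $z\in T[n](F_v)$. By Lemma 5.1a we may conjugate $z$ into the finite group $A[n]$. Its centralizer $L$ is a Levi subgroup, because $n$ is prime to the bad primes.

For small $\mathcal U$ the element $\exp U$ is an $n$-th power in $T(F_v)$, so it commutes with $\tilde z$. Hence $O(\tilde\delta^n,\tilde f)$ is a constant depending on $z$, times the orbital integral at $\exp(nU)$ of the idempotent of $\mathcal K$ on $G(F_v)$.

By parabolic descent, after normalization this is the orbital integral on $L$ of a smooth compactly supported function. Rescale its argument by $n$ and translate it by $z$. Harish-Chandra descent at $z$ then produces a function on $G(F_v)$ with the required normalized orbital integrals. Sum these functions over the conjugacy classes of $z$. ∎

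Next let $v$ have large residue characteristic. Fix an additive character $\psi$ of level one. Let $\Xi\in\mathfrak g(F_v)$ be regular elliptic, and suppose that all roots take values of the same valuation $-r<0$ on it. Its centralizer $T$ fixes a point $x$ of the building. The Killing form defines a character
$$\chi_\Xi(\exp U)=\psi\big((\Xi,U)\big)$$
of the Moy–Prasad group $G_{x,r}$. This pro-$p$ group lifts uniquely to the cover. An irreducible representation is *toral supercuspidal* if it contains some $\chi_\Xi$.

A *cusp form* is a compactly supported function whose integrals along all translates of unipotent radicals of proper parabolic subgroups vanish. A function is *stable* if its regular orbital integrals are constant on stable classes.

**Lemma 5.3.** *Let $\tilde\pi_v$ be toral supercuspidal. There are matching stable cusp forms $\tilde f$ and $f$ such that $\tilde f$ has nonnegative trace on every irreducible representation, and positive trace on $\tilde\pi_v$.*

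*Proof.* Let $\Xi_j$ represent the conjugacy classes in the stable class of $\Xi$, with tori $T_j$ and points $x_j$. By [Ad, Lemma 2.3.2], every element of the coset $\Xi_j+\mathfrak g_{x_j,-r+}$ is $G_{x_j,0+}$-conjugate into $\Xi_j+\mathfrak t_{j,-r+}$.

So the characteristic function $\varphi_j$ of this coset is supported on regular elliptic elements. Its orbital integral is a positive constant on the conjugates of $\Xi_j+\mathfrak t_{j,-r+}$ and vanishes elsewhere. Hence some combination $\varphi=\sum a_j\varphi_j$ with $a_j>0$ is stable.

The support of $\varphi$ meets no proper parabolic subalgebra, so its Fourier transform $\hat\varphi$ is a cusp form. The orbital integral of $\hat\varphi$ at a regular elliptic $U$ is $\int\varphi(U')\hat\mu_{U'}(U)\,dU'$, where $\hat\mu_{U'}$ is the Fourier transform of the orbital measure of $U'$. Fourier transforms of stable orbital measures are stable [Wa97]. Therefore $\hat\varphi$ is stable.

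Through $\exp$, the function $\hat\varphi$ becomes a positive combination $\phi$ of the idempotents of the characters $\chi_{\Xi_j}$. Let $\tilde f$ be the same combination on the cover. Let $f(u)=\phi(u^n)$ for topologically unipotent $u$, and let $f$ vanish elsewhere.

If $\delta$ is not elliptic, the orbital integrals vanish on both sides. If $\delta$ is elliptic and $\delta^n$ is topologically unipotent, then so is $\delta$, by Lemma 5.1a. In that case $|D(\delta^n)|=|D(\delta)|$ and $O(\tilde\delta^n,\tilde f)=O(\delta,f)$. ∎

Now let $v\nmid n$, let $I$ be the Iwahori subgroup, and let $\lambda\in Y$ be strictly dominant. Put $a=\lambda(\varpi)$ and
$$x^\lambda=\frac{q^{-\langle\rho,\lambda\rangle}}{\mathrm{vol}(I)}\,\mathbf 1_{IaI},\qquad \tilde x^\lambda=\frac{q^{-n\langle\rho,\lambda\rangle}}{\mathrm{vol}(I)}\,\mathbf 1_{I\tilde a^nI}.$$
These are commuting Bernstein–Zelevinsky generators of the two Iwahori–Hecke algebras. Savin's isomorphism [Sa, GG] sends $\tilde x^\lambda$ to $x^\lambda$, is the identity on the finite Hecke algebra, and induces the Shimura lift.

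The traces of $\tilde x^\lambda$ and $x^\lambda$ on a representation are sums $\sum\chi(\lambda)$ over its *weights*. These are the characters $\chi$ of $Y$ that occur in its $I$-fixed vectors, counted with multiplicity.

**Lemma 5.4.** *The functions $\tilde x^\lambda$ and $x^\lambda$ are supported on regular semisimple elements, and they match.*

*Proof.* Since $a$ is strictly dominant, every element of $IaI$ is $I$-conjugate into $aA(O)$. For $a'\in aA(O)$ we have $g^{-1}a'g\in IaI$ exactly when $g\in A(F_v)I$. So the normalized orbital integral of $x^\lambda$ is $1$ on the conjugates of $aA(O)$, and $0$ elsewhere.

For $\delta\in A(F_v)$, we have $\delta^n\in a^nA(O)$ if and only if $\delta\in aA(O)$. The element $\tilde\delta^n$ is then central in the preimage of $A(F_v)$ and lies in $\tilde a^n\mathbf k(A(O))$. The same computation therefore applies on the cover. ∎

Finally, the cover splits at the archimedean places. Let $K_\infty$ be a maximal compact subgroup of the complex group $G(F_\infty)$. By the trace Paley–Wiener theorem [CD], the normalized orbital integrals of $K_\infty$-finite test functions are exactly the $W$-invariant functions in $C_c^\infty(A(F_\infty))$ that are finite under the maximal compact subgroup of $A(F_\infty)$.

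This space is preserved by pullback along $\delta\mapsto\delta^n$. So every $K_\infty$-finite $\tilde f_\infty$ has a $K_\infty$-finite matching function. On the spectral side, this pullback multiplies infinitesimal characters by $n$.

### 5.3. The trace identity

Let $\tilde f=\bigotimes\tilde f_v$ and $f=\bigotimes f_v$ match at every place and be $K_\infty$-finite. Suppose that they are as in Lemma 5.3 at two places $v_1,v_2$, and as in Lemma 5.4 at a third place $v_3$.

**Proposition 5.5.** *For every infinitesimal character $\nu$,*
$$\sum_{\nu(\tilde\sigma)=\nu}\operatorname{mult}(\tilde\sigma)\operatorname{tr}\tilde\sigma(\tilde f)=\sum_{\nu(\sigma)=n\nu}\operatorname{mult}(\sigma)\operatorname{tr}\sigma(f). \tag{5.1}$$
*The sums are finite and run over cuspidal representations, genuine on the left.*

*Moreover, let $v\ne v_1,v_2,v_3$ be a finite place and let $f_v$ be arbitrary. Then the right side does not change when $f_v$ is conjugated by $G_{ad}(F_v)$.*

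*Proof.* We use the simple trace formula, from [Ar, §7] for $G$ and [Li14] for $\widetilde G$. It applies to a function that is a cusp form at two places and has regular semisimple support at a third. It says that the trace on the cuspidal spectrum equals
$$\sum_\gamma\int_{T(F)\backslash G(\mathbb A)}f(g^{-1}\gamma g)\,dg,$$
where $\gamma$ runs over the regular elliptic classes in $G(F)$ and $T$ is the centralizer of $\gamma$. The hypothesis of [Li14] concerns only real places, and $F$ has none.

On the cover, the term of $\gamma$ vanishes unless $\gamma$ commutes with $T(\mathbb A)$. By Lemma 5.1, $\gamma$ is then $\delta^n$ for a unique $\delta\in T(F)$, and its rational lift is $\tilde\delta^n$. On $G$, the condition at $v_3$ forces $\delta^n$ to be regular. So both sums run over the elliptic classes $\delta$ with $\delta^n$ regular.

Fix a stable class that contributes to either side. Its torus $T$ is anisotropic at $v_1$. The sets $H^1(F,G)$ and $H^1(F_v,G)$ are trivial. So its global and local conjugacy classes are parametrized by $H^1(F,T)$ and $H^1(F_v,T)$. Consider the Tate–Nakayama sequence
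$$0\to\ker^1(F,T)\to H^1(F,T)\to\bigoplus_vH^1(F_v,T)\to X_*(T)_\Gamma\to0.$$

The summand at $v_1$ alone surjects onto $X_*(T)_\Gamma$, and the orbital integrals at $v_1$ are constant on it. Using also the product formula for the discriminants, we find that the two contributions are
$$c(T)\prod_vJ(\delta,\tilde f_v)\qquad\text{and}\qquad c(T)\prod_v\mathrm{SO}(\delta,f_v),$$
where
$$c(T)=\mathrm{vol}\big(T(F)\backslash T(\mathbb A)\big)\,\frac{|\ker^1(F,T)|}{|X_*(T)_\Gamma|}.$$
Hence the total cuspidal traces agree. The formula for $G$ also shows that its trace depends only on stable orbital integrals, which are invariant under $G_{ad}(F_v)$.

To separate infinitesimal characters we use Arthur's multipliers, as in [AC, Chapter 2, §15]. Applying a multiplier $\hat\alpha(\nu)$ to $\tilde f_\infty$ and $\hat\alpha(\nu/n)$ to $f_\infty$ preserves matching. Both traces converge absolutely. The infinitesimal characters that occur are Hermitian, and the multipliers are dense among continuous functions vanishing at infinity on the set of such characters. So the identities hold for each $\nu$ separately.

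The resulting sums are finite by Harish-Chandra's finiteness theorem. ∎

### 5.4. Proof of Theorem B

**Lemma 5.6.** *Let $\pi^\circ$ be an irreducible $K$-spherical representation of $G(F_v)$. It has a weight $\chi$ such that every irreducible representation with weight $\chi$ is $G_{ad}(F_v)$-conjugate to $\pi^\circ$.*

*Proof.* Realize $\pi^\circ$ in an unramified principal series $I(\chi)$ with $|\chi|$ antidominant. This is the restriction of an unramified principal series $I'$ of $G_{ad}(F_v)$.

The Levi subgroups of $G_{ad}$ have connected centre, so their unitary unramified principal series are irreducible [Ke]. By the Langlands classification, $I'$ has a unique irreducible subrepresentation, and it is spherical.

The image of $G(F_v)$ in $G_{ad}(F_v)$ is normal of finite index. So the socle of $I(\chi)$ is the restriction of that subrepresentation, and its constituents form one $G_{ad}(F_v)$-orbit containing $\pi^\circ$. By Frobenius reciprocity, every irreducible representation with the weight corresponding to $\chi$ embeds in $I(\chi)$. ∎

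Let $\tilde\pi$ be as in Theorem B, with toral components at $v_1$ and $v_2$. Let $S$ be a finite set of places containing $v_1$, $v_2$ and the archimedean places, and such that outside $S$ the representation $\tilde\pi_v$ is unramified and the residue characteristic is large.

For $v\notin S$, let $\pi_v^\circ$ be the Shimura lift of $\tilde\pi_v$. Let $\chi_v$ be its weight from Lemma 5.6. By Savin's isomorphism, $\chi_v$ is also a weight of $\tilde\pi_v$.

Fix the following matching pairs at the places of $S$:

- at infinity, a $K_\infty$-finite function $\tilde f_\infty=h*h^*$ that acts nontrivially on $\tilde\pi_\infty$, and a matching function;
- at $v_1$ and $v_2$, the pairs of Lemma 5.3;
- at the other places of $S$, the pairs of Lemma 5.2, with $\mathcal K$ fixing a nonzero vector of $\tilde\pi_v$.

Each of these functions on the cover has nonnegative trace on every irreducible unitary representation, and positive trace on the corresponding component of $\tilde\pi$.

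Fix $v_3\notin S$, and let $S'$ be any finite set of places disjoint from $S\cup\{v_3\}$. Use the pairs $(\tilde x^{\lambda_v},x^{\lambda_v})$ at $v\in S'\cup\{v_3\}$. Use the units at all remaining places, where they match by Corollary 4.5. Apply (5.1) with $\nu=\nu(\tilde\pi)$.

As a function of $(\lambda_v)$, the left side is a finite combination of characters with nonnegative coefficients. The character $\prod\chi_v(\lambda_v)$ has positive coefficient, because of $\tilde\pi$. Characters are linearly independent on the semigroup of strictly dominant elements. So this character also occurs on the right.

We can therefore choose $\lambda_{v_3}$ so that the virtual representation
$$V=\sum_{\nu(\sigma)=n\nu}\operatorname{mult}(\sigma)\operatorname{tr}\sigma^{S'}(f^{S'})\,[\sigma_{S'}]$$
has the weight $(\chi_v)_{v\in S'}$ with nonzero multiplicity. Here $\sigma$ runs over the cuspidal representations with Iwahori-fixed vectors at $S'$.

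By Lemma 5.6, some $G_{ad}(F_{S'})$-conjugate of $\bigotimes_{v\in S'}\pi_v^\circ$ has nonzero coefficient in $V$. By the last assertion of Proposition 5.5 and the linear independence of characters, conjugate representations have equal coefficients in $V$. So $\bigotimes_{v\in S'}\pi_v^\circ$ itself occurs.

We have found, for every $S'$, a cuspidal representation $\sigma$ with $\sigma_v=\pi_v^\circ$ for all $v\in S'$. It has infinitesimal character $n\nu$. It is unramified outside $S\cup\{v_3\}$ and has Iwahori-fixed vectors at $v_3$. The fixed function $f_S$ acts nontrivially on it.

Only finitely many cuspidal representations satisfy these last conditions. As $S'$ increases, one of them, say $\pi$, therefore serves for every $S'$. Then $\pi_v=\pi_v^\circ$ for all $v\notin S\cup\{v_3\}$. ∎

**Remark 5.7.** The proof also shows that the infinitesimal character of $\pi$ is $n$ times that of $\tilde\pi$, and that $\pi$ is supercuspidal at $v_1$ and $v_2$. No condition is imposed on $\tilde\pi$ at any other place.
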